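\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Torsion of surfaces with $p_g=0$]{On the torsion of surfaces of general type with $p_g=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torsion groups of complex surfaces of general type with $p_g=0$ are studied by means of theta functions of paracanonical curves. It is proved that the $3$-primary part of such a group has order at most $3^5$ and the $5$-primary part has order at most $5^3$. Both bounds are attained. It is also shown that the cup product on the $2$-torsion distinguishes the two families of Burniat surfaces with $K^2=4$. Consequently, two Burniat surfaces are homotopy equivalent only if they are deformation equivalent.
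\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A minimal surface $X$ of general type with $p_g=0$ has $1\le K_X^2\le 9$, and its torsion group $\Tors(X)=\Tors\Pic(X)\simeq H_1(X,\Z)$ is finite. Kulikov \cite{Ku} draws attention to the problem of finding the groups which occur. By the work of Miyaoka, Reid and Xiao, the order is at most $5$ for $K_X^2=1$ and at most $9$ for $K_X^2=2$ (see \cite{Mi}, \cite{Re} and the survey \cite{BCP}). For arbitrary $K_X^2$ there are the general estimates of Kweon \cite{Kw} and Gu \cite{Gu} for the N\'eron--Severi torsion. They are very far from the examples: Gu's bound is $(768\gamma^5(\gamma+2))^{\gamma}$, where $\gamma$ is the genus of a very ample curve.

In this paper the exact maximum, over all values of $K_X^2$, is found for the primes $3$ and $5$. Denote by $\Tors(X)_{(p)}$ the Sylow $p$-subgroup of $\Tors(X)$.

\begin{thm}\label{main}
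For every surface $X$ of general type with $p_g=0$,
$$|\Tors(X)_{(3)}|\le 3^5,\qquad |\Tors(X)_{(5)}|\le 5^3 .$$
The odd part of $\Tors(X)$ is generated by at most five elements, and its part prime to $6$ by at most three. All four bounds are attained.
\end{thm}

Theorem \ref{main} falls short of a list of all torsion groups. It does not concern the prime $2$, and the estimates which we obtain for $p\ge7$ are not claimed to be sharp.

The second result concerns the multiplicative structure on the $2$-torsion. The Burniat surfaces with given $K^2$ form one connected family, except for $K^2=4$, where there are two families. Members of different families are not isomorphic \cite{Ku}, and not even deformation equivalent, although they have the same fundamental group \cite{BC2}.

\begin{thm}\label{burniat}
The two families of Burniat surfaces with $K^2=4$ have non-isomorphic cohomology rings modulo $2$. Therefore two Burniat surfaces are homotopy equivalent if and only if they are deformation equivalent.
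\end{thm}

The proof of Theorem \ref{main} uses, as in \cite{Mi} and \cite{Re}, a curve $C\in|K_X+\alpha|$ with $\alpha$ torsion. The theta divisor of $C$ contains all but two points of a translate of $\Tors(X)$. The addition formula then gives a sparse matrix of rank at most $2^{K_X^2+1}$. Arguments of this shape are standard in extremal combinatorics, and second order theta functions were used in \cite{MaP} and \cite{PS} to count points of order two on theta divisors. The rank of this matrix is not enough for Theorem \ref{main}, since it allows $(\Z/3\Z)^6$ and $(\Z/5\Z)^4$. These groups are excluded by computing the derivatives of the Kummer map at the torsion points and varying the curve $C$.

The plan of the paper is the following. In section 1, we show that paracanonical curves, which may be non-reduced, can be smoothed as abstract curves. In section 2, this is used to obtain the main inequality. The bounds of Theorem \ref{main} are proved in section 3. Section 4 contains the extremal examples and the proof of Theorem \ref{burniat}.

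\section{Paracanonical curves}

Throughout, $X$ is a minimal complex surface of general type with $p_g=0$. Then $q(X)=0$ and $b_2(X)=10-K_X^2$. Put $K=K_X$ and $g=K^2+1$. For $\beta\in\Tors(X)$ put
$$h(\beta)=h^1(K+\beta)=h^1(-\beta)=h^0(\Omega_X^1\otimes\beta).$$
The equalities follow from Serre duality and from Hodge symmetry for flat unitary line bundles. We call $\beta$ {\it regular} if $h(\beta)=0$. By the Riemann--Roch theorem, $h^0(K+\beta)=1+h(\beta)$ for $\beta\ne0$. For regular $\beta\neq0$, let $s_\beta$ be a generator of $H^0(K+\beta)$ and let $D_\beta$ be its divisor.

Fix a regular class $\alpha\neq0$ and put $C=D_\alpha$.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] We have $h^0(\cO_C)=1$ and $h^1(\cO_C)=g$. Restriction embeds $\Tors(X)$ in $J=\Pic^0(C)$.
\item[(ii)] The restriction $H^0(X,2K+\alpha)\to H^0(\omega_C)$ is an isomorphism.
\item[(iii)] For $\beta\in\Tors(X)$, the bundle $\cO_C(K+\beta)$ has Euler characteristic $0$. It has a non-zero section if and only if $\beta\ne0,\alpha$. If, moreover, $\beta$ and $\alpha-\beta$ are regular, then its sections are the multiples of $s_\beta$.
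\end{itemize}
\end{lem}

\begin{proof}
Since $C$ is nef and big, $H^i(\beta-C)=0$ for $i=0,1$ and all torsion $\beta$. Hence $H^0(\cO_C(\beta))=H^0(X,\beta)$. Together with the adjunction formula this gives (i). Statement (ii) follows from $H^0(K)=H^1(K)=0$. For $\beta\ne\alpha$, statement (iii) follows from the exact sequence
$$0\to\cO_X(\beta-\alpha)\to\cO_X(K+\beta)\to\cO_C(K+\beta)\to0,$$
and the case $\beta=\alpha$ is Serre dual to the case $\beta=0$.
\end{proof}

\begin{prop}\label{smooth}
The curve $C$ is the special fibre of a flat projective family over $\mathbb C[[\tau]]$ with smooth generic fibre.
\end{prop}

\begin{proof}
Embed $C$ in a projective space $\mathbb P$ so that $H^1(\cO_C(1))=0$. Let $H$ be an irreducible component of the Hilbert scheme passing through $C$, taken with the reduced structure, and let $C'$ be its general member. Then $C'$ is locally a plane curve and $H^1(\cO_{C'}(1))=0$. By the Euler sequence, $H^1(T_{\mathbb P}|_{C'})=0$. If $N$ is the normal bundle of $C'$, then $\dim H\ge\chi(N)$ by \cite[I.2]{Ko}. Put
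$$\mathcal T_{C'}=\operatorname{coker}(T_{\mathbb P}|_{C'}\to N).$$
The formation of this sheaf commutes with base change. Let $\mathcal Q$ be its quotient by the largest subsheaf with finite support, and let $N'=\ker(N\to\mathcal Q)$.

Let us show that $\chi(\mathcal Q)\le0$. By generic smoothness, near a general point of a component of $C'$ the reduction of the universal curve is smooth over $H$. Therefore the universal curve is given there by $y^m=0$ in suitable relative plane coordinates, and so it is locally trivial. Since $\mathcal Q$ is pure, the tangent space to $H$ at $C'$ lies in $H^0(N')$. The map $T_{\mathbb P}|_{C'}\to N'$ has a cokernel with finite support, whence $H^1(N')=0$. Thus
$$\chi(N)\le\dim H\le h^0(N')=\chi(N)-\chi(\mathcal Q).$$

Assume that $\mathcal Q\ne0$. The relative Quot scheme is proper, so $\mathcal T_C$ has a quotient with the same Hilbert polynomial as $\mathcal Q$. The sheaf $\mathcal T_C$ is the restriction of $\cO_C(C)$ to the singular scheme of $C$. Hence this quotient is $\cO_S(C)$ for a one-dimensional subscheme $S$, whose divisorial part $B$ satisfies $0<B\le C-C_{\rm red}$. Since $C$ is numerically equivalent to $K$,
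$$\chi(\mathcal Q)\ge\chi(\cO_B(C))=\tfrac12B(C-B).$$
The last number is positive, because a nef and big effective divisor is $1$-connected. This is a contradiction.

So $\mathcal Q=0$, and $C'$ is a reduced curve with planar singularities. The vanishing of $H^1(T_{\mathbb P}|_{C'})$ now implies that $H^1(N)=0$ and that $H^0(N)\to H^0(\mathcal T_{C'})$ is onto. Hence all deformations of the singular points are realized in $H$. As $C'$ is general, it is smooth.
\end{proof}

\section{Theta functions of the second order}

In this section, $T\subset\Tors(X)$ is a subgroup of odd order and $\alpha\in T$ is a regular class of order $n>1$. Write $\alpha=2\delta$ with $\delta\in\langle\alpha\rangle$. The bundle $\kappa=\cO_C(K+\delta)$ is a theta characteristic of $C=D_\alpha$. Put
$$\Theta=\{z\in J\mid H^0(\kappa\otimes z)\ne0\}.$$
Locally on $J$, the cohomology of $\kappa\otimes z$ is computed by a square matrix. We take its determinant $\theta$ as the equation of $\Theta$. By Lemma \ref{basic}, $\Theta$ is a divisor, and for $t\in T$
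\begin{equation}\label{pattern}
\theta(t)\ne0\quad\text{if and only if}\quad t=\pm\delta .
\end{equation}

Suppose that $\delta+t$ and $\delta-t$ are non-zero and regular. Then $H^0(\kappa\otimes t)$ and $H^1(\kappa\otimes t)$ are one-dimensional. The derivative of $\theta$ at $t$ in a direction $u\in H^1(\cO_C)$ is the map between these spaces given by the cup product with $u$. By duality, $d\theta(t)$ is a non-zero multiple of
\begin{equation}\label{ell}
\ell_t=s_{\delta+t}\,s_{\delta-t}\in H^0(X,2K+\alpha)=H^1(\cO_C)^* .
\end{equation}
In particular, $d\theta(t)\neq0$.

\begin{prop}\label{kernel}
There exist a vector space $V$ of dimension at most $2^g$, a non-degenerate symmetric or skew-symmetric form on $V$, and a section $\varphi$ of $V\otimes\cO_J(2\Theta)$ such that, in local trivializations and up to invertible factors,
\begin{equation}\label{add}
\langle\varphi(z),\varphi(w)\rangle=\theta(z+w)\,\theta(z-w),\qquad \varphi(-z)=\varphi(z).
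\end{equation}
\end{prop}

\begin{proof}
Take the family given by Proposition \ref{smooth}. Since $h^0(\cO_C)=1$, its relative $\Pic^0$ is a smooth algebraic group space $\mathcal J$ over $\mathbb C[[\tau]]$ with connected fibres \cite[8.3, 8.4]{BLR}. Line bundles on $C$ extend to the family, and multiplication by $2$ on $\mathcal J$ is \'etale. Hence $\kappa$ extends to a relative theta characteristic, and $\Theta$ extends to a symmetric relative Cartier divisor, which we denote by the same letter.

On $\mathcal J\times\mathcal J$ consider the divisor
$$\mathcal D=\{z+w\in\Theta\}+\{z-w\in\Theta\}.$$
The generic fibre of $\mathcal J$ is a Jacobian. There $\mathcal D$ is the divisor of a section $\Phi$ of $\cO(2\Theta)\boxtimes\cO(2\Theta)$, and $h^0(2\Theta)=2^g$. The special fibre $J\times J$ is reduced and irreducible. Therefore, after multiplication by a power of $\tau$, the section $\Phi$ is regular everywhere and has divisor $\mathcal D$. This determines $\Phi$ up to a unit of $\mathbb C[[\tau]]$. So $\Phi$ is preserved up to sign by the involutions $(z,w)\mapsto(w,z)$ and $(z,w)\mapsto(-z,w)$.

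All determinants $\det(\Phi(z_i,w_j))$ of size $2^g+1$ vanish on the generic fibre, hence also on the special one. It follows that the sections $\Phi(\cdot,w)$, $w\in J$, span a space $V'\subset H^0(J,\cO_J(2\Theta))$ of dimension at most $2^g$, and that $\Phi|_{J\times J}$ is a non-degenerate element of $V'\otimes V'$. Take for $V$ the dual of $V'$ and for $\varphi$ the evaluation map.
\end{proof}

A coset $S\ne\langle\alpha\rangle$ of $\langle\alpha\rangle$ in $T$ will be called {\it good} if all elements of $S\cup(-S)$ are regular and the forms $\ell_t$, $t\in S$, are not all proportional. Since $\ell_{-t}=\ell_t$, the good cosets come in pairs $S,-S$.

\begin{thm}\label{ineq}
If $k$ is the number of good cosets, then
$$|T|-\frac{|T|}{n}+k\le 2^{K^2+1}.$$
\end{thm}

\begin{proof}
Let $z\in J$ be general, and let $U\subset V$ be spanned by the vectors $\varphi(z+t)$, $t\in T$. By (\ref{pattern}) and (\ref{add}), the entry $\langle\varphi(z+t),\varphi(z+t')\rangle$ of their Gram matrix is non-zero if and only if $t-t'=\pm\delta$. So this matrix is block diagonal, with one block for each coset of $\langle\alpha\rangle$.

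For a vector $(r_t)$ in the kernel of a block, the coordinates $r_{t-\delta}$ and $r_{t+\delta}$ determine each other. Since $2\delta=\alpha$, each block has corank at most $1$. The blocks are obtained from one another by translating $z$, so they all have the same rank. If they are invertible, then $|T|\le2^g$, and we are done because $k\le|T|/n$.

Assume that all blocks have rank $n-1$, and put $d=\dim(U\cap U^\perp)$. Then $\dim U=|T|-|T|/n+d$ and $d\le 2^g-\dim U$, that is,
$$|T|-\frac{|T|}{n}+2d\le2^g .$$
It remains to prove that $d\ge k/2$.

From each pair of opposite cosets $S',-S'$ such that $2S'$ is good choose one. Let $P$ be the union of the chosen cosets, so that $|P|=nk/2$. Let $U_1\subset U$ be spanned by the vectors $\varphi(z\pm t)$, $t\in P$. The pairing between $U_1$ and $U$ has rank $(n-1)k$. Hence $d\ge\dim U_1-(n-1)k$, and it suffices to show that
\begin{equation}\label{goal}
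\dim U_1\ge \frac{nk}2+\frac{(n-1)k}2 .
\end{equation}
By (\ref{add}), the space $U_1$ is spanned by the vectors $\varphi(t\pm z)$. Specialize $z$ to $\exp(\varepsilon u)$ with general $u\in H^1(\cO_C)$, and let $\varepsilon$ tend to $0$. By semicontinuity, $\dim U_1$ is at least the dimension of the span of the vectors $\varphi(t)$ and $\partial_u\varphi(t)$, $t\in P$.

For $t,t'\in P$ we have $t+t'\notin\langle\alpha\rangle$, and so $\theta(t+t')=0$. It follows from (\ref{pattern}) -- (\ref{add}) that $\langle\varphi(t),\varphi(t')\rangle=0$ and
\begin{equation}\label{der}
\langle\partial_u\varphi(t),\varphi(t')\rangle=
\begin{cases}c_{t,t'}\,\ell_{t+t'}(u)&\text{if }t-t'=\pm\delta,\\ 0&\text{otherwise,}\end{cases}
\end{equation}
where the constants $c_{t,t'}$ are non-zero and do not depend on $u$. For general $u$, the blocks of the matrix (\ref{der}) have corank at most $1$, as above. Thus the vectors $\partial_u\varphi(t)$ span a space of dimension at least $(n-1)k/2$ modulo the vectors $\varphi(t)$.

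Finally, the vectors $\varphi(t)$, $t\in P$, are linearly independent. Indeed, let $\sum r_t\varphi(t)=0$. Applying (\ref{der}) with all $u$, we obtain
$$c_{t,t+\delta}\,r_{t+\delta}\,\ell_{2t+\delta}+c_{t,t-\delta}\,r_{t-\delta}\,\ell_{2t-\delta}=0,\qquad t\in P.$$
If one coefficient on a coset $S'\subset P$ is non-zero, then so are all coefficients on $S'$, and the forms $\ell_t$, $t\in2S'$, are all proportional. This is impossible, since $2S'$ is good. Inequality (\ref{goal}) is proved.
\end{proof}

\section{Estimate of the primary torsion}

We use the following two consequences of known classifications.
\begin{itemize}
\item[(A)] If $K^2=9$, then $|\Tors(X)|<512$. Such an $X$ is one of the $100$ fake projective planes \cite{PY}, \cite{CS}, and the groups $H_1$ are listed in the tables accompanying \cite{CS}.
\item[(B)] If $X$ is isogenous to a product, i.e., has a finite \'etale covering which is a product of two curves, then $|\Tors(X)|<512$. These surfaces are classified in \cite{BCG}; see \cite{BCF} for the completed list and for the groups $H_1$.
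\end{itemize}

\begin{lem}\label{regular}
Assume that $X$ is not isogenous to a product, and let $T\subset\Tors(X)$ be a subgroup of odd order. Then
\begin{itemize}
\item[(i)] for each $\beta\in T$, at least one of the classes $\beta,-\beta$ is regular;
\item[(ii)] if $K^2=8$, then all but at most two elements of $T$ are regular.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y\to X$ be the \'etale covering associated with $T$. The spaces $H^0(\Omega^1_X\otimes\beta)$ are the eigenspaces of the Galois group in $H^0(\Omega^1_Y)$. We claim that $\omega\wedge\omega'\ne0$ for any two linearly independent eigenforms $\omega,\omega'$.

Assume the contrary. By the Castelnuovo--de Franchis theorem, $\omega$ is the pull-back of a form under a fibration $Y\to B$ onto a curve of genus $b\ge2$. The Galois group permutes the fibres, since $\omega$ is an eigenform. Let $G$ be its image in $\operatorname{Aut}B$, and let $Y'\to X$ be the intermediate covering with group $G$. The fibrations $Y'\to B$ and $X\to B/G\simeq\mathbb P^1$ have the same general fibre, of genus $\gamma\ge2$.

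Let $m_i$ be the branching indices of $B\to\mathbb P^1$; they are odd. As $Y'\to X$ is \'etale, the corresponding fibres of $X$ have the form $m_iF_i$. Since $KF_i$ is even, $m_i$ divides $\gamma-1$. By the Hurwitz formula,
$$\frac{(b-1)(\gamma-1)}{|G|}=-(\gamma-1)+\sum_i\frac{m_i-1}2\cdot\frac{\gamma-1}{m_i}$$
is a positive integer. Hence $\chi(\cO_{Y'})=|G|\le(b-1)(\gamma-1)$. By \cite[III.18]{BHPV}, this is possible only if $Y'\to B$ is a holomorphic fibre bundle. Its structure group is finite, so $X$ is isogenous to a product. This contradiction proves the claim.

The product of forms belonging to $\beta$ and $-\beta$ lies in $H^0(K)=0$, which gives (i). For an eigenform $\omega\ne0$, the form $i\omega\wedge\overline\omega$ descends to $X$ and defines a non-zero isotropic class in $H^2(X,\mathbb R)$. By the claim, the classes coming from different elements of $T$ have positive product, and so they are not proportional. If $K^2=8$, then $b_2(X)=2$ and there are only two isotropic lines. This gives (ii).
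\end{proof}

\begin{lem}\label{average}
Let $T\simeq(\Z/p\Z)^r$, where $p$ is an odd prime and $r\ge3$. Assume that all but at most two elements of $T$ are regular. Then, for a suitable regular class $\alpha\ne0$ in $T$, there are at least $p^{r-2}-2$ good cosets.
\end{lem}

\begin{proof}
Call a pair $(\alpha,\beta)$ {\it admissible} if $\alpha,\beta$ are linearly independent and all elements of $\langle\alpha,\beta\rangle$ are regular. Call $\alpha\neq0$ admissible if all elements of $\langle\alpha\rangle$ are regular. Such $\alpha$ exist. Each of them belongs to at least $p^r-2p^2$ admissible pairs $(\alpha,\beta)$, since $\beta$ has to avoid at most two planes.

Let $(\alpha,\beta)$ be admissible. If the coset $\beta+\langle\alpha\rangle$ is not good, then $\ell_{\beta-\delta}=s_\beta s_{\alpha-\beta}$ and $\ell_{\beta+\delta}=s_{\alpha+\beta}s_{-\beta}$ are proportional. This means that
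\begin{equation}\label{tele}
D_{\alpha+\beta}-D_{\alpha-\beta}=D_\beta-D_{-\beta}
\end{equation}
as divisors on $X$. The $p$ pairs $(\alpha+j\beta,\beta)$, $j\in\Z/p\Z$, are all admissible. The sum of the left hand sides of (\ref{tele}) over these pairs is zero, while the sum of the right hand sides is $p(D_\beta-D_{-\beta})\ne0$.

So (\ref{tele}) fails for at least a fraction $1/p$ of all admissible pairs. Therefore, for some admissible $\alpha$, at least $(p^r-2p^2)/p$ elements $\beta$ lie in good cosets. Each coset has $p$ elements, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the bounds in Theorem \ref{main}]
The torsion group is a birational invariant, so we may take $X$ minimal. Let $p$ be odd and put $T=\Tors(X)_{(p)}$. It is enough to show that $|T|<625$. Indeed, then $|T|\le3^5$ for $p=3$ and $|T|\le p^3$ for $p\ge5$.

Assume that $|T|\ge625$. By (A) and (B), we have $K^2\le8$, and $X$ is not isogenous to a product. Let $n$ be the exponent of $T$. By Lemma \ref{regular} (i), there is a regular class of order $n$, and Theorem \ref{ineq} gives
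$$|T|\Big(1-\frac1n\Big)\le2^{K^2+1}.$$
The left hand side exceeds $256$, whence $K^2=8$. If $n\ge7$, it exceeds $512$. So $n=3$ or $5$, and $T\simeq(\Z/3\Z)^6$ or $T\simeq(\Z/5\Z)^4$.

By Lemma \ref{regular} (ii), we may choose $\alpha$ as in Lemma \ref{average}. For this $\alpha$, Theorem \ref{ineq} gives
$$p^r-p^{r-1}+p^{r-2}-2\le512 .$$
The left hand side equals $565$ for $p^r=3^6$ and $523$ for $p^r=5^4$. This is a contradiction.
\end{proof}

\section{Examples}

{\bf 4.1.} {\it Extremal surfaces.} For $G=(\Z/3\Z)^2$ and for $G=(\Z/5\Z)^2$ there are free actions of $G$ on a product of curves whose quotient is a surface of general type with $p_g=0$ and $K^2=8$. The first example is due to Bauer and Catanese, and the second one to Beauville (see \cite{BC1}). By \cite{Sh} and \cite{BCF}, their torsion groups are
$$(\Z/3\Z)^5\quad\text{and}\quad(\Z/5\Z)^3,$$
respectively. Thus all the bounds are attained, and the proof of Theorem \ref{main} is complete. Both surfaces are $G$-coverings of $\mathbb P^1\times\mathbb P^1$ branched along fibres of the two rulings. So they are birational to coverings of the plane of the type considered in \cite{Ku}.

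Theorem \ref{ineq} becomes an equality for the Godeaux surface, where $K^2=1$ and $T=\Z/5\Z$, and for the surfaces of \cite{MP} with $K^2=2$ and $T=\Z/9\Z$.

\medskip
{\bf 4.2.} {\it Burniat surfaces with $K^2=4$.} We follow the notation of \cite[4.2]{Ku}. The lines $L_1,\dots,L_4$ pass through $p_1$, the lines $L_4,\dots,L_7$ through $p_2$, and the lines $L_7,L_8,L_9,L_1$ through $p_3$. There are two triple points. One is $p_4=L_3\cap L_6\cap L_9$. The other is $p_5=L_2\cap L_5\cap L_8$ for the surface $X'$, and $p_5=L_2\cap L_5\cap L_9$ for the surface $X''$.

Blow up these five points. Let $E_i$ be the exceptional curves, and keep the notation $L_j$ for the strict transforms. The Burniat surface is the $(\Z/2\Z)^2$-covering $f:X\to\widetilde{\mathbb P}^2$ whose branch curves, grouped according to their inertia subgroups, are
$$\{L_1,L_2,L_3,E_2\},\qquad\{L_4,L_5,L_6,E_3\},\qquad\{L_7,L_8,L_9,E_1\}.$$
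For a branch curve $B$ put $f^*B=2R_B$.

By \cite{Ku}, the space $W=H^1(X,\Z/2\Z)$ has dimension $4$. Its elements are the double coverings given by $\sqrt{\prod l_j^{x_j}}$, where $l_j$ is an equation of $L_j$, and the vector $x\in(\Z/2\Z)^9$ has zero sum over all lines and over the lines through each triple point. Such vectors are taken modulo the characters of the Galois group of $f$. Each class has a unique representative with $x_3=x_6=x_9=0$. For this representative put $x_{L_j}=x_j$ and
$$x_{E_1}=x_1+x_2+x_4,\qquad x_{E_2}=x_4+x_5+x_7,\qquad x_{E_3}=x_7+x_8+x_1 .$$
The remaining relations are $x_1+x_2+x_4+x_5+x_7+x_8=0$ and
$$x_2+x_5+x_8=0\ \text{ for }X',\qquad x_2=x_5\ \text{ for }X''.$$

For $x\in W$ consider the bilinear form $q_x(y,z)=(x^2yz)[X]$ on $W$. It depends linearly on $x$. For a branch curve $B$ put $\omega_B(y,z)=(yz)[R_B]$.

\begin{lem}\label{cup}
We have $q_x=\sum_Bx_B\,\omega_B$. If $B$ meets the other branch curves in exactly four points, three of which lie on curves $B_1,B_2,B_3$ with the same inertia subgroup, then
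$$\omega_B=(y_{B_1}+y_{B_3})\wedge(y_{B_2}+y_{B_3}),$$
where the coordinates $y_{B_i}$ are regarded as linear forms on $W$.
\end{lem}

\begin{proof}
The class $x^2$ is the reduction modulo $2$ of the first Chern class of the $2$-torsion line bundle defined by $x$. This bundle is $\cO_X(\sum x_BR_B-f^*M)$, where $2M\sim\sum x_BB$. The branch curves generate $\Pic\widetilde{\mathbb P}^2$: the curves $E_1,E_2,E_3,L_1$ give the class of a line, and then $L_3$ and $L_2$ give $E_4$ and $E_5$. Hence $f^*M$ is divisible by $2$, and the first statement follows.

The curve $R_B$ is a double covering of $B$ branched at the four given points. Adding a character of the Galois group to $y$, we can achieve $y_B=0$. This does not change the sums $y_{B_i}+y_{B_j}$. Then $y|_{R_B}$ is the class of order at most two given by the even set of those points $B\cap B'$ for which $y_{B'}=1$. The product of two such classes is the parity of the intersection of the corresponding sets. This gives the second statement.
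\end{proof}

\begin{proof}[Proof of Theorem \ref{burniat}]
The curve $E_1$ meets $L_1,L_2,L_3,L_4$, and the curve $L_1$ meets $L_5,L_6,E_3,E_1$. In the case of $X'$, the curve $L_2$ meets $L_7,L_9,E_1,L_6$. By Lemma \ref{cup},
$$\omega_{E_1}=y_1\wedge y_2,\qquad\omega_{L_1}=y_5\wedge y_{E_3},\qquad\text{and, for $X'$,}\quad\omega_{L_2}=y_7\wedge y_{E_1}.$$
The same formulas hold after the cyclic shift $L_j\mapsto L_{j+3}$, $E_i\mapsto E_{i+1}$.

Let $a\in W$ have $a_1=a_4=1$ and the other $a_j$ equal to zero. Then $a_{E_1}=0$ and $a_{E_2}=a_{E_3}=1$. On both surfaces,
\begin{align*}
q_a&=\omega_{L_1}+\omega_{L_4}+\omega_{E_2}+\omega_{E_3}\\
&=y_5\wedge(y_{E_3}+y_4)+y_8\wedge(y_{E_1}+y_7)=y_5\wedge(y_2+y_8).
\end{align*}
On $X''$ this is the form $y_2\wedge y_8$, which has rank $2$.

On $X'$ we get $q_a=0$, and there $y_1+y_4+y_7=0$. Let $b\in W$ have $b_2=b_5=1$ and the other $b_j$ equal to zero. Then
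$$q_b=\omega_{L_2}+\omega_{L_5}+\omega_{E_1}+\omega_{E_2}=y_4\wedge y_2+y_7\wedge y_5 ,$$
which has rank $4$. The space $W$ is the direct sum of two planes, whose non-zero elements are the cyclic shifts of $a$ and of $b$, respectively. Therefore every form $q_x$ on $X'$ has rank $0$ or $4$.

The set of ranks of the forms $q_x$ is an invariant of the ring $H^*(X,\Z/2\Z)$. So the rings of $X'$ and $X''$ are not isomorphic. Finally, $K^2=10-b_2$ is a homotopy invariant, and each family of Burniat surfaces is connected \cite{Ku}. This gives the second statement of the theorem.
\end{proof}

\end{document}
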